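\documentclass{llncs}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\pen}{pen}
\DeclareMathOperator{\dip}{dip}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\OPT}{OPT}

\begin{document}
\title{Weighted matching in general graphs in near-quadratic time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Suppose that each edge of a graph has a price, and that paying it raises the weights of both end points by one. Finding the cheapest way to raise every weight by exactly one is the minimum-cost perfect matching problem. For dense graphs with $n$ vertices and large integer prices, the best running time has remained $n^{2.5}$, up to logarithmic factors, since the work of Gabow and Tarjan in 1991.

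We give a Las Vegas algorithm with running time $n^2\log^{O(1)}(nW)$, where $W$ bounds the absolute values of the prices. This is nearly linear in the size of a dense input. The algorithm runs many short blossom searches, each of which sees only a random sample of the edges. A single search may produce a badly infeasible dual solution. We show that a suitable average is feasible, and that it can be converted back into a laminar solution.
\end{abstract}

\section{Introduction}

Six empty boxes stand in two groups of three. In one step you may choose two boxes and drop an orange into each. This costs $1$ if the boxes belong to the same group and $10$ otherwise. How cheaply can you get exactly one orange into every box?

The answer is $12$. To see that nothing cheaper works, charge $\frac12$ to each box and $4\frac12$ to each group. Every step costs at least the charges of its two boxes and of the groups whose boundary it crosses. Both boundaries must be crossed, because three is odd.

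This is a priced version of node-balancing by edge-increments. Eisenbrand, Moran, Pinchasi and Skutella~\cite{EMPS} characterized the graphs in which all node weights can be balanced, and reduced the algorithmic question to matching problems. With prices, already the simplest instance is the weighted matching problem of Edmonds~\cite{Edmonds}, and the charges above are his dual variables. We ask how fast this problem can be solved.

Throughout, the graph has $n$ vertices and $m$ edges, the costs are integers of absolute value at most $W$, and $\Ot$ hides powers of $\log(nW)$.

\medskip\noindent
We obtain the following \emph{results}.
\begin{enumerate}[i)]
\item A minimum-cost perfect matching, and likewise a maximum-weight matching, of an arbitrary graph can be computed by a Las Vegas algorithm in expected time $\Ot(n^2)$. This is the main result. (Theorem~\ref{thm:main})
\item In a blossom search the slack of an edge may first grow and then shrink again. One can forgive a $\Theta(1/\log n)$ fraction of this growth on all edges at once, and the paths found remain short. (Theorem~\ref{thm:path})
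\item Searches of this kind, with $O(n)$ dual steps in total, can be run in time $\Ot(n^2)$ so that every edge constraint holds approximately on average. (Theorem~\ref{thm:sample})
\item The cheapest way to balance node weights at a given level with total deficit $D$ can be found in time $\Ot(m+n+D^2)$. A shortest path in an undirected graph with negative edges but no negative cycle can be found in time $\Ot(n^2)$. (Theorem~\ref{thm:app})
\end{enumerate}

\subsubsection*{Related work}
Gabow~\cite{Gabow} implements Edmonds' algorithm in time $O(mn+n^2\log n)$. The scaling algorithm of Gabow and Tarjan~\cite{GT} takes time $\Ot(m\sqrt n)$, which Duan, Pettie and Su~\cite{DPS} sharpened to $O(m\sqrt n\log(nW))$. Other algorithms pay a factor $W$: the algebraic algorithm of~\cite{CGS} takes time $\Ot(Wn^\omega)$, and a maximum-weight matching can be found with $W$ cardinality computations~\cite{HK,Pettie}. For bipartite graphs, interior point methods give $\Ot(m+n^{1.5})$~\cite{BLN} and, for polynomially bounded costs, $m^{1+o(1)}$~\cite{CKL}.

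For \emph{unweighted} general graphs, two recent preprints give time $m^{1+o(1)}$ (OpenAI~\cite{OpenAI}) and $n^{2+o(1)}$ (Li, Li and Zhang~\cite{LLZ}). To our knowledge, Theorem~\ref{thm:main} is the first polynomial improvement on~\cite{GT} for weighted general graphs that keeps the dependence on $W$ polylogarithmic. It is an improvement when $m\ge n^{3/2+\Omega(1)}$, and not for sparser graphs.

Two earlier works are especially close to ours. From Li, Li and Zhang~\cite{LLZ} we take the idea of feeding a search with edges sampled at self-adjusting rates, the use of expanders for this sampling, and the separate treatment of large blossoms in it. From Duan, Pettie and Su~\cite{DPS} we take the plan of a scale: dissolve the large blossoms, solve again inside the small ones, and postpone the last few free vertices. One counting argument is in the style of Clarkson~\cite{Clarkson}. The new ingredients are Theorem~\ref{thm:path}, the guarantee for each individual edge in Theorem~\ref{thm:sample}, and the passage from an averaged dual to a laminar one in Lemma~\ref{lem:laminar}.

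\section{Matchings, duals and blossoms}
\label{sec:prelim}

What does the algorithm maintain? Let $G=(V,E)$ be a simple graph. It is convenient to add to $E$ a one-element edge $\{v\}$, a \emph{stub}, at each vertex $v$. The other edges are \emph{proper}. All edges have costs $c_e$. An edge \emph{leaves} a set $S$ if it has exactly one end in $S$, and $\delta(S)$ is the set of these edges. A matching $M$ is a set of disjoint edges. Its uncovered vertices are \emph{free} and form the set $F(M)$. Because of the stubs a perfect matching exists, and $\OPT$ denotes the minimum cost of one.

For a real function $x$ on the odd subsets of $V$ put
\[
\val(x)=\sum_S x(S),\qquad x[e]=\sum_{S:\,e\in\delta(S)}x(S),\qquad x[v]=\sum_{S\ni v}x(S).
\]
We call $x[e]$ the \emph{load} of $e$, and $c_e-x[e]$ its \emph{slack}. Edges of slack zero are \emph{tight}. The function $x$ is \emph{feasible} if all slacks are non-negative and $x(S)\ge0$ whenever $|S|\ge3$. For odd $S$, the number
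\[
\cro_M(S)=|M\cap\delta(S)|+|F(M)\cap S|
\]
is odd, and it equals $1$ for singletons. Double counting gives
\begin{equation}\label{eq:count}
\sum_{e\in M}x[e]+\sum_{v\in F(M)}x[v]=\sum_S x(S)\cro_M(S).
\end{equation}
Hence the \emph{defect} of $M$ has two expressions,
\begin{align}
\df(M,x)&=c(M)+\sum_{v\in F(M)}x[v]-\val(x)\label{eq:def1}\\
&=\sum_{e\in M}(c_e-x[e])+\sum_S x(S)(\cro_M(S)-1).\label{eq:def2}
\end{align}
For feasible $x$ it is non-negative. In particular $\val(x)\le\OPT$.

A \emph{blossom} is either a single vertex, or the union of an odd number, at least three, of disjoint blossoms, its children, joined in a cycle by \emph{cycle edges}. A \emph{blossom system} $\Omega$ is a partition of $V$ into \emph{top} blossoms, together with all their descendants. A matching $M$ \emph{fits} $\Omega$ if $\cro_M(S)=1$ for all $S\in\Omega$ and each proper edge of $M$ inside a blossom is a cycle edge. For every vertex $v$ of a blossom, the other vertices of the blossom can be matched in this fashion. Then $v$ is called the \emph{base}.

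A \emph{state} is a tuple $(c,x,\Omega,M)$ in which $x$ is feasible for $c$ and vanishes outside $\Omega$, all cycle edges are tight, and $M$ fits $\Omega$. Its value is $\val(x)$. It is \emph{tight} if $\df(M,x)=0$.

We shall repeatedly replace $c$ by smaller costs $c'\le c$. The \emph{discount} of this change is the maximum of $c(N)-c'(N)$ over all matchings $N$. Discounts of successive changes at most add up. Three simple operations will be used.

\paragraph{Tightening.} Lowering the cost of each edge of $M$ to its load makes a state tight. The discount is at most $\df(M,x)$.

\paragraph{Fitting.} Let $N$ be any matching, and let $p=\sum_Sx(S)(\cro_N(S)-1)$. As long as some top blossom $S$ has $\cro_N(S)\ge3$, delete it from $\Omega$ and set $x(S)=0$. Then rematch $N$ inside the top blossoms along cycle edges. In time $\Ot(n)$ this gives a state with free set $F(N)$. The value drops by at most $p/2$. Rematching does not increase~\eqref{eq:def2}, so by~\eqref{eq:def1} the new defect is at most $\df(N,x)+p/2$.

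\paragraph{Rounding to a unit $u$.} In a tight state, let $d(S)=\sum_{S'\supseteq S}x(S')$ for each non-singleton blossom $S$. A proper edge $vw$ has load $x[v]+x[w]-2d(S)$, where $S$ is the smallest blossom containing it; the last term is absent if there is none. Round all $x[v]$ and all costs down, and all $d(S)$ up, to multiples of $u$. This defines a feasible function, and loads fall by less than $4u$. Then lower the costs of matched edges and cycle edges to their loads. We get a tight state in which all numbers are multiples of $u$. The discount and, by~\eqref{eq:def1}, the loss in value are at most $2nu$.

\medskip
We use one search of Edmonds' algorithm as a black box.

\begin{theorem}[Edmonds~\cite{Edmonds}; see~\cite{GMG,Gabow}]\label{thm:edmonds}
Start from a tight state with free set $F$. One can change $x$ and $\Omega$ so that the state stays tight and $x[v]$ increases at unit rate for each $v\in F$, until a prescribed time has passed or an augmentation is found. An augmentation gives a tight state whose free set is $F$ minus one or two vertices. Only top blossoms have their $x$-values changed, at rate $\pm1$. The search takes time $\Ot(n^2)$.
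\end{theorem}

Stubs only add two stopping rules to the usual ones: an augmenting path may end with a tight stub, or in a blossom that is matched by a stub. In particular, a search without a time limit ends with an augmentation if $F\ne\emptyset$. By~\eqref{eq:def1}, the value grows at rate $|F|$.

\section{A search with rebates}
\label{sec:search}

How much can one cheat in a blossom search and still find short paths? We describe a search that may overlook edges, and that may use an edge before it is tight.

The input is a graph $H$, possibly with stubs, a system of \emph{old} blossoms, and a matching $M$ of proper edges that fits it. Edges have lengths $\ell_e\ge0$, which vanish on $M$ and on the cycle edges. Each non-singleton old blossom has an integer capacity $\pi(S)\ge0$. Finally there is a positive integer $L$, and we put
\[
h_L=1+\tfrac12+\dots+\tfrac1L,\qquad \eps=\frac1{100\,h_L}.
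\]

The search maintains the usual alternating forest, whose nodes are top blossoms labeled \emph{outer} or \emph{inner}. Initially the blossoms with a free vertex are outer and all others are unlabeled. The free vertices are called \emph{roots}. The search also maintains a function $\Delta$ on odd sets, initially zero. In this section and the next, loads refer to $\Delta$. There are four operations.
\begin{itemize}
\item \emph{Grow.} Along an edge from an outer to an unlabeled top blossom, make the latter inner and its mate outer.
\item \emph{Shrink.} Along an edge between two outer blossoms of one tree, form a new outer blossom.
\item \emph{Expand.} Replace a non-singleton inner blossom $S$ with $\Delta(S)=-\pi(S)$ by its children. Those on the even path between its two forest edges are labeled alternately, and the others become unlabeled.
\item \emph{Succeed.} Stop at an edge between outer blossoms of different trees, or at a stub of an outer vertex.
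\end{itemize}
A \emph{step} adds $1$ to $\Delta(S)$ for each outer blossom and subtracts $1$ for each inner one.

We recall the standard properties of this process. Outer vertices stay outer, and inner blossoms are old. Matched edges always have load zero. Each outer vertex $w$ has an even alternating path $P(w)$ from its root, made of forest edges and cycle edges, such that $M\triangle P(w)$ fits the current blossom system.

The load of an edge $e$ cannot rise until one of its ends is outer, and it cannot fall afterwards. Let $\dip(e)$ be the total amount by which it has fallen. The \emph{rebate} of $e$ is $\eps\dip(e)$ if $e$ is proper and not contained in an old blossom, and zero otherwise. We call $e$ \emph{ripe} if it has an outer end and
\[
\Delta[e]\ \ge\ \theta_e:=\ell_e-\text{rebate of }e .
\]
A ripe edge stays ripe.

The search has a set of \emph{known} edges, which may grow in any manner. It applies the four operations, along known ripe edges only, until none is possible. Then it takes a step and repeats. It \emph{fails} if it takes $L$ steps without succeeding. Loads and dips are at most $2L$, so a ripe edge has length at most $3L$.

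For a matching $N$ let $\pen(N)=\sum_S\pi(S)(\cro_N(S)-1)$, where $S$ runs over the non-singleton old blossoms.

\begin{theorem}\label{thm:path}
At every moment, each outer vertex $w$ satisfies
\[
\ell(P(w))+\pen(M\triangle P(w))\le4L .
\]
\end{theorem}

The difficulty is that every edge of a long path might receive a rebate of order $\eps L$. We show that the total dip along the path is at most $O(\log L)$ times its length, suitably measured.

\begin{proof}
Let $P=P(w)$, let $\rho$ be its root, and let $N=M\triangle P$. An old blossom $S$ is \emph{intact} if $\cro_N(S)=1$, and \emph{broken} otherwise. A broken blossom has been expanded. Thus it was inner for exactly $\pi(S)$ steps, and $\Delta(S)=-\pi(S)$. Applying~\eqref{eq:count} to $N$ and to $M$ gives
\[
\sum_{e\in P}\Delta[e]+\pen(N)=\Delta[\rho]-\Delta[w]\le2L .
\]
For $e\in P$ let $\hat\ell_e$ be its current load plus its rebate. An unmatched edge of $P$ either was ripe when it was used, or is an old cycle edge whose load has never fallen. Hence $\hat\ell_e\ge\ell_e\ge0$. Since loads first fall and then rise, the load of $e$ has never exceeded $\hat\ell_e$. With $Z=\hat\ell(P)+\pen(N)$ we have
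\begin{equation}\label{eq:Z}
Z\le2L+\eps\sum_{e}\dip(e),
\end{equation}
where the sum is over the edges of $P$ that receive a rebate. We must show $Z\le4L$.

For a subpath $Q$ of $P$ let $\br(Q)=\sum_{S\text{ broken}}\pi(S)\,|Q\cap\delta(S)|$. A broken $S$ has $|P\cap\delta(S)|\le\cro_N(S)+1\le2(\cro_N(S)-1)$, so
\begin{equation}\label{eq:br}
\br(P)\le2\pen(N).
\end{equation}

Let $X$ be an intact blossom that meets $P$. At most one unmatched edge of $P$ leaves $X$, and none does if $w\in X$. At most one matched edge leaves $X$, and none does if $\rho\in X$. Therefore $P$ meets $X$ in a subpath, and if $\rho\notin X$ then the matched edge leaving $X$ lies on $P$.

A \emph{link} is an unmatched edge of $P$ that is not contained in an intact blossom. Only links receive rebates. Deleting the links cuts $P$ into \emph{pieces}. A piece is \emph{awake} at a given step if it contains an outer vertex. By the previous paragraph,
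\begin{equation}\label{eq:awake}
\text{a piece that meets an intact inner blossom is awake.}
\end{equation}
A \emph{run} at step $\tau$ is a maximal sequence of consecutive awake pieces such that each link between them has an outer end. Its \emph{age} is the number of steps, up to and including $\tau$, at which one of its pieces was awake. Runs only grow and merge. Consequently, runs of the same age are disjoint, even if they occur at different steps.

Extend a run $R$ to a subpath $R^+$ as follows. On each side, if the bounding link has an outer end, add that link and the next piece, which is not awake. Call $R$ \emph{interior} if $R^+$ contains neither the first nor the last piece of $P$. At each step at most two runs are not interior.

\medskip\noindent
\emph{Claim. An interior run $R$ of age $\alpha$ satisfies $\alpha\le\hat\ell(R^+)+3\br(R^+)$.}
\smallskip

Let $\tau$ be the step at which $R$ occurs. By construction, the two end vertices of $R^+$ are not outer up to step $\tau$, and each is followed on $P$ by a link. Call a step \emph{obstructed} if an edge of $R^+$ leaves a broken inner blossom during it. There are at most $\br(R^+)$ such steps, so we may assume that one of the last $\alpha$ steps is unobstructed. Let $\sigma$ be the first such step, and let $p\le\br(R^+)$ be the number of the last $\alpha$ steps that precede it.

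At step $\sigma$ the path $R^+$ has an outer vertex, so it meets no broken inner blossom. Among the labeled blossoms that meet $R^+$ at this step, choose $X_0$ of minimum depth in the forest. If $X_0$ is outer, let $z$ be a vertex of $X_0$ on $R^+$, and let $Q$ be the subpath from $z$ to either end of $R^+$. If $X_0$ is inner, it is intact and its matched edge lies on $R^+$. In this case let $z$ be the outer end of that edge, and let $Q$ lead from $z$ away from $X_0$ to an end of $R^+$. In both cases let $y$ be the other end of $Q$.

Consider the matched edges that lie on the forest path from the root to the top blossom of $z$, or inside inner blossoms on this path. At step $\sigma$ none of them is on $Q$, by the choice of $X_0$. Growing, shrinking and expanding never enlarge this set of edges. Hence, from step $\sigma$ on, no matched edge of $Q$ leaves the top blossom of $z$.

Now fix any step up to $\tau$. For a top blossom $X$, let $a(X)$ and $\mu(X)\le1$ be the numbers of unmatched and matched edges of $Q$ that leave $X$. Since matched edges keep load zero, the total load of $Q$ changes in this step by
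\[
\sum_{X\text{ outer}}(a(X)-\mu(X))+\sum_{X\text{ inner}}(\mu(X)-a(X)).
\]
Note that $a(X)+\mu(X)$ has the parity of $|X\cap\{y,z\}|$. We bound the terms.
\begin{itemize}
\item An outer $X$ with $z\notin X$ contains neither end of $Q$, and contributes at least $0$.
\item An intact inner $X$ has $a(X)\le1$, and $a(X)=0$ if $y\in X$, because the link at $y$ leaves $X$. So it contributes at least $0$ if $z\notin X$, and at least $-1$ in any case.
\item An outer $X$ with $z\in X$ contributes at least $-1$. From step $\sigma$ on it has $\mu(X)=0$ and contributes at least $1$.
\item The broken inner blossoms contribute at least $-\br(R^+)$ over all steps together.
\end{itemize}
Before the last $\alpha$ steps, $z$ is neither outer nor, by~\eqref{eq:awake}, in an intact inner blossom. So after step $\tau$ the load of $Q$ is at least $(\alpha-p)-p-\br(R^+)$. It is at most $\hat\ell(R^+)$, and the claim follows.

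\medskip
The extensions of disjoint runs cover each edge at most three times. By the claim and~\eqref{eq:br}, the whole search therefore has at most $3(\hat\ell(P)+3\br(P))/\alpha\le18Z/\alpha$ interior runs of age $\alpha$. The number of runs, summed over all steps, is thus at most $2L+18h_LZ$.

Each unit of dip of a link arises in a step in which the link has no outer end and leaves an inner blossom. Broken blossoms account for at most $\br(P)\le2Z$ units. If the blossom is intact, then by~\eqref{eq:awake} the link bounds a run on that side. Each run has two sides, so the total dip of the links is at most $4L+38h_LZ$. Now~\eqref{eq:Z} gives $Z\le2.04L+0.38Z$, and so $Z\le4L$. \qed
\end{proof}

\section{Looking at few edges}
\label{sec:sample}

Which edges should a search know? We inspect an edge less and less often as long as the inspections show no harm. The edge may then be overloaded by a small fraction of its total movement. The part of this movement that comes from dips is paid for by the rebates.

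From now on $\Lambda=\log(nW)$ refers to the original input, also inside recursive calls. The notation $\Ot$ hides powers of $\Lambda$. \emph{High probability} means probability $1-2^{-\gamma\Lambda}$, where the constant $\gamma$ can be made as large as we wish.

Consider $T\le4n/L$ consecutive searches, each with step bound $L$. Search $i$ runs on a graph $H_i$ with lengths $\ell_i$, and its input may depend on the earlier searches. Call a blossom \emph{large} if it has more than $L$ vertices, and \emph{small} otherwise. We assume the following.
\begin{enumerate}[(A)]
\item $H_i$ arises from $G$ by deleting $O(n)$ edges and adding at most $n$ vertices and $O(n)$ edges. Each length can be evaluated in time $\Ot(1)$.
\item No large old blossom is ever labeled.
\end{enumerate}
Let $\Delta_i$ be the final function of search $i$, and let $\Delta_i^\circ$ be obtained from it by setting it to zero on the large blossoms.

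\begin{theorem}\label{thm:sample}
The known edges can be chosen so that, with high probability, all searches together take time $\Ot(n^2)$, and each edge $e$ of $G$ satisfies
\begin{equation}\label{eq:avg}
\sum_{i:\,e\in H_i}\Delta_i^\circ[e]\ \le\sum_{i:\,e\in H_i}\bigl(2\ell_i(e)+5\bigr).
\end{equation}
Moreover, $\Delta_i[e]\le\ell_i(e)+2$ for each added edge $e$ of $H_i$.
\end{theorem}

The implementation relies on a known data structure. The volume of a vertex set is its degree sum. A graph is a \emph{$\phi$-expander} if every vertex set with at most half of the total volume is left by at least $\phi$ times its volume many edges.

\begin{theorem}[Bernstein et al.~\cite{BBG}]\label{thm:exp}
For some $\phi=1/\log^{O(1)}n$, one can maintain a partition of the edges of an $n$-vertex graph into $\phi$-expanders that have $\Ot(n)$ vertices in total. Initialization takes time $\Ot(m+n)$, and each edge insertion or deletion takes amortized time $\Ot(1)$. This holds with high probability against an adaptive adversary.
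\end{theorem}

\begin{proof}[of Theorem~\ref{thm:sample}]
\emph{The rule.} At the start of a search, the known edges are the stubs, the added edges, and the edges inside small old blossoms. The load of a known ripe edge does not rise in a step, since otherwise an operation would have been possible. So these edges end the search with load at most $\ell_e+2$.

Any other edge of $H_i$ is \emph{watched} in a step if its load changes in this step or it leaves a large outer blossom. The step is \emph{overdue} for a watched edge $e$ if the load of $e$ rises and is already at least $\theta_e+2$ beforehand. Otherwise the step is \emph{ordinary} for $e$.

Each edge has a counter $j_e$, initially $0$, which is kept from one search to the next. Its \emph{level} is $\lfloor j_e/q\rfloor$, where the integer $q$ is a sufficiently large multiple of $\Lambda/\eps$. In each step, every watched edge is \emph{inspected} independently with probability $p_e=2^{-\text{level}}$. An inspected edge is known from the end of this step to the end of the search. Its counter is reset to $0$ if the step is overdue, and increased by $1$ otherwise.

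Suppose that a step is overdue for $e$. Then $e$ has not been inspected earlier in this search, so $p_e$ has not changed during the search. Also, a load rises by at most $2$ per step, so there was an earlier step in which $e$ was ripe and its load rose. We call the first such step of a search the \emph{first chance} of $e$. In particular, there are no overdue steps at level $0$.

\smallskip
\emph{Few steps are overdue.} Cut the history of $e$ into \emph{lives} at the resets, and consider a life that reaches level $s\ge1$ and no further. Among its overdue steps, only the last can be an inspection. Each of them is an inspection with probability at least $2^{-s}$, so with high probability there are $O(\Lambda2^s)$ of them. On the other hand, $q$ ordinary steps were inspections at level $s-1$. By the Chernoff bound, with high probability this took at least $q2^{s-2}$ ordinary steps. There are at most $TL\le4n$ steps, so all levels are $O(\log n)$. Moreover, the total numbers $O_e$ and $A_e$ of overdue and ordinary steps of $e$ satisfy
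\begin{equation}\label{eq:OA}
O_e\le\tfrac\eps4A_e .
\end{equation}

Consider one search in which $e$ is not known from the start. If $e$ lies inside a large old blossom, then by (B) it is never watched and has load zero. Otherwise $\theta_e=\ell_e-\eps\dip(e)$. Let $g_e$ be the number of steps in which $e$ leaves a large outer blossom. At most $\dip(e)$ steps lower the load, and at most $\ell_e+\dip(e)+3$ ordinary steps raise it. So the search has at most $\ell_e+2\dip(e)+3+g_e$ ordinary steps. The final load is at most $\ell_e-\eps\dip(e)+4$ plus twice the number of overdue steps. Summing over these searches and using~\eqref{eq:OA}, we get
\begin{align*}
\sum\Delta[e]&\le\sum\Bigl(\ell_e-\eps\dip(e)+4+\tfrac\eps2\bigl(\ell_e+2\dip(e)+3+g_e\bigr)\Bigr)\\
&\le\sum(2\ell_e+5+g_e).
\end{align*}
The dips have cancelled. As $\Delta^\circ[e]=\Delta[e]-g_e$, this proves~\eqref{eq:avg}.

\smallskip
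\emph{Few edges are inspected.} Whether the load of an edge of $G$ rises is determined by the partition of $V$ into top blossoms and by their labels. There are at most $(3n)^n$ labeled partitions. Fix one of them and a search, and consider the first chances of the edges whose load would rise under this partition. The probability that their inspection probabilities add up to $z$ or more before any of them is an inspection is at most $e^{-z}$. Take $z=\Theta(n\Lambda)$ and apply a union bound over partitions and searches.

At any step, no edge whose load actually rises was inspected at an earlier first chance in this search. Hence, with high probability, at every step the sum of $p_e$ over the edges for which the step is overdue is $O(n\Lambda)$. So there are $\Ot(n^2)$ resets, and thus $\Ot(n^2)$ lives. A life has $O(q\log n)$ inspections. Therefore, with high probability, the number of inspections is $\Ot(n^2)$, and so is the sum of $p_e$ over all steps and watched edges.

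\smallskip
\emph{Drawing the sample.} For the duration of a search, \emph{suspend} the edges that are missing from $H_i$ or lie inside a small old blossom. Whenever a small blossom is formed, also suspend the edges inside it. This concerns $O(nL)$ vertex pairs per search.

Represent each unsuspended proper edge $vw$ of $G$, with $v<w$, by an edge between $(v,0)$ and $(w,1)$. For each level, maintain the graph of its edges by Theorem~\ref{thm:exp}. The total number of updates is $\Ot(n^2)$.

In a step, give the pair $(v,0),(v,1)$ the colors $(+,-)$ if the top blossom of $v$ is small and outer, $(-,+)$ if it is inner, $(0,0)$ if it is unlabeled, and $(X,X)$ if it is the large outer blossom $X$. An unsuspended edge is watched exactly if its ends have different colors.

In each expander, set aside a color class of largest volume. Every other class has at most half of the volume. So the other classes together have volume at most $2/\phi$ times the number of watched edges of this expander, and every watched edge has an end in one of them. Scan their incidence arrays with geometrically distributed jumps. Keep the watched edges that are hit, accepting each edge from only one designated end. This draws the sample in time $\Ot(n+\sum_{e\text{ watched}}p_e)$ with high probability.

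\smallskip
\emph{Running the search.} We store $\Delta[v]$ for all vertices and steps in a table of size $O(nL)$. While $v$ and $w$ are in different top blossoms, the load of $vw$ is $\Delta[v]+\Delta[w]$ plus twice the capacity of the old blossoms that contain both. Thus loads and dips can be computed in time $\Ot(1)$.

Once $v$ is outer, a known edge $vw$ between different top blossoms is ripe after $t$ steps exactly if $\Delta[w]+t$ is at least a fixed key. We put the edge with this key into a heap at $w$. The heap of $w$ is consulted after each step, insertion and change of label. If $w$ is unlabeled, the minimum tells whether we can grow. If $w$ is outer, all ripe edges are removed from the heap and processed. Stubs are checked directly.

By (B), a vertex lies in at most $L$ blossoms that get expanded, so it changes its label $O(L)$ times. Shrinking is done with the usual union-find structure. A search thus takes time $\Ot(nL)$ plus $\Ot(1)$ per known edge. Since $TL\le4n$, the theorem follows. \qed
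\end{proof}

\section{A near-quadratic algorithm for weighted matching}
\label{sec:main}

We now put the searches to work.

\begin{theorem}\label{thm:main}
There is a Las Vegas algorithm that, given a graph with $n$ vertices and integer costs of absolute value at most $W$, finds a minimum-cost perfect matching, or reports that no perfect matching exists, in expected time $n^2\log^{O(1)}(nW)$. The same holds for maximum-weight matching.
\end{theorem}

The algorithm is a recursive procedure \textsc{Solve}. It is given a graph with stubs and a tolerance $\eta>0$. It returns a tight state with a perfect matching, whose costs arise from the given ones by a discount of at most $\eta$. Recursive calls are made on at most $n/k$ vertices, for a parameter $k=\Lambda^{O(1)}$ chosen at the end. Their only purpose is to make cycle edges tight.

\begin{lemma}[Repair]\label{lem:repair}
Let $x$ be feasible for $c$, with laminar support consisting of sets of size at most $n/k$, and let $\eta>0$. By calling \textsc{Solve} with tolerance $\eta/n$ on disjoint sets of size at most $n/k$, one obtains a tight state $(c',x',\Omega',M')$ with discount at most $\eta$ and blossoms of size at most $n/k$, such that $\val(x')\ge\val(x)-\eta$ and $x'[v]\le x[v]$ for all $v$.
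\end{lemma}

\begin{proof}
For each maximal non-singleton set $B$ of the support, call \textsc{Solve} on $G[B]$, giving the stub at $v$ the cost $x[v]$. The restriction of $x$ to the subsets of $B$ is feasible for this instance. The returned function has value at least the optimum of the instance minus $\eta/n$, and we substitute it for this restriction. No $x[v]$ increases, so the stubs and the edges leaving $B$ stay feasible. Adopt the returned blossoms and the returned costs of proper edges, and let $M'$ consist of the proper edges of the returned matchings. \qed
\end{proof}

The average of many searches is far from laminar. We do not uncross it. We use it only as a guarantee that one exact search will run for a long time.

\begin{lemma}\label{lem:laminar}
Let $(c,x,\Omega,M)$ be a state with free set $F$ and blossoms of size at most $n/k$. Let $\bar x$ be feasible for $c$ and given as a sum of $O(n)$ functions with laminar supports. Let $\lambda\ge3$ and $D\ge1$, and suppose that each of
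\[
\df(M,x),\qquad\df(M,\bar x),\qquad\sum_{v\in F}\max\{0,\;x[v]+\lambda-\bar x[v]\}
\]
is at most $D$. With one repair and time $\Ot(n^2)$, one obtains a tight state with free set $F$, blossoms of size at most $n/k$, discount $O(D+k\lambda)$, and value at least
\[
\val(x)+|F|(\lambda-3)-O(D+k\lambda).
\]
\end{lemma}

\begin{proof}
Set $\bar x(S)=0$ for all $S$ with $\cro_M(S)\ge3$. This keeps $\bar x$ feasible. By~\eqref{eq:count} and~\eqref{eq:def2}, it lowers the loads on $M$ and the numbers $\bar x[v]$, $v\in F$, by at most $\frac32D$ in total. These loads and numbers can be computed in time $\Ot(n)$ per laminar summand.

For each $e\in M$, lower the cost to $\min\{x[e],\bar x[e]\}$. In each of the two functions, lower the singleton at one end of $e$ until $e$ is tight. Then lower $x$ on the singletons of $F$, where necessary, so that
\begin{equation}\label{eq:gap}
x[v]+\lambda\le\bar x[v]\qquad(v\in F).
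\end{equation}
Call the new costs $c'$. Both functions are feasible for $c'$, and $M$ has defect zero with respect to both. The discount and the loss in $\val(x)$ are $O(D)$.

Repair $x$ with $\eta=1$. By~\eqref{eq:def1}, $M$ has defect at most $1$ afterwards. Fit $M$ to the new blossoms and tighten. We obtain a tight state $(c'',x'',\Omega'',M'')$ with free set $F$, in which~\eqref{eq:gap} still holds and $c''(M'')\le c'(M)$. The discount from $c'$ to $c''$ is at most $\frac52$, and the value has dropped by at most $\frac32$.

Run the search of Theorem~\ref{thm:edmonds} for time $\lambda-3$. Suppose that it augments at a time $t\le\lambda-3$, giving a matching $N$ with free set $F\setminus U$, where $U\ne\emptyset$. Both $M''$ and $N$ have defect zero at that time, so
\[
c''(N)=c''(M'')+\sum_{v\in U}(x''[v]+t)\le c'(M)+\sum_{v\in U}\bar x[v]-3 .
\]
But $\df(N,\bar x)\ge0=\df(M,\bar x)$ for the costs $c'$, which means
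\[
c'(N)\ge c'(M)+\sum_{v\in U}\bar x[v].
\]
This contradicts $c'(N)-c''(N)\le\frac52$. So the search runs to the end and gains $|F|(\lambda-3)$ in value.

Blossoms with more than $n/k$ vertices can only have been formed in this search. Fewer than $k$ of them grow at any time, so their $x$-values add up to at most $k\lambda$. Delete them and tighten. \qed
\end{proof}

The next lemma says that in near-quadratic time one can either match many vertices cheaply or increase the value substantially.

\begin{lemma}[Phase]\label{lem:phase}
There is an absolute constant $C\ge1$ with the following property. Suppose we are given a tight state with $r$ free vertices and blossoms of size at most $n/k$, a unit $u>0$, and an integer $L$ with $12\le L\le n/k$. With at most one repair and time $\Ot(n^2)$, one obtains with high probability a tight state with no new free vertices, blossoms of size at most $n/k$, and discount at most $Cnu$, such that
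\begin{enumerate}[a)]
\item at least $n/L$ fewer vertices are free and the value has dropped by at most $Cnu$, or
\item the value has grown by at least $(rL/4-Cn)u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Round to the unit $u$, and rescale so that $u=1$. All constants hidden in $O(\cdot)$ below are absolute.

\smallskip
\emph{Stripping the large blossoms.} As before, large means more than $L$ vertices. Lower $x$ on the large blossoms, from the top down, so that each of their numbers $d(S)$ becomes $\max\{0,d(S)-8L\}$. Delete the large blossoms for which it becomes zero. The cycle edges of the remaining blossoms stay tight. Call the resulting state $(c,x_1,\Omega_1,M_1)$.

Let $h(v)\le8L$ be the decrease of $x[v]$. Each unit removed from a large blossom contributes more than $L$ to $\sum_vh(v)\le8Ln$. So the value drops by at most $8n$, and $\df(M_1,x_1)\le8n$. The function $h$ is constant on each remaining blossom, and equals $8L$ on the large ones. Each proper edge $vw$ now has slack at least $|h(v)-h(w)|$.

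The free vertices with $h(v)=0$ will be the roots of our searches. At most $n/L$ free vertices are not roots, because a top blossom contains at most one free vertex.

\smallskip
\emph{The searches.} Let $T$ be the power of two with $2n/L\le T<4n/L$. For $i=1,\dots,T$ we build a graph $H_i$ from the state $(c,x_i,\Omega_i,M_i)$. For each top blossom without a root, match its base $v$ to a new vertex $v'$ by an edge of length zero. Replace each edge $e\in M_i$ that leaves a top blossom by an unmatched copy $e'$ on the corresponding new vertices. The length of an edge of $G$, or of its copy, is its slack under $x_i$. The old blossoms are those of $\Omega_i$, with capacities $x_i(S)$, and the new singletons. Thus the search has to pay for the slack of matched edges too.

Run the search as in Theorem~\ref{thm:sample}. If it fails, keep the state. If it succeeds, augment in $H_i$. Then return to $G$ by deleting the new vertices and restoring those replaced edges whose copies are unmatched. This gives a matching $N$ of $G$ in which one or two roots are no longer free.

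The augmenting path consists of one ripe edge and at most two disjoint paths $P(w)$. The changes of $\cro(S)$ along these paths add up, and adding the ripe edge does not increase $\cro(S)$. By Theorem~\ref{thm:path}, $\pen(N)\le8L$ and $\df(N,x_i)\le\df(M_i,x_i)+11L$. Fitting $N$ gives the next state. Consequently $x_1\ge x_2\ge\cdots$, and
\begin{equation}\label{eq:drift}
\df(M_i,x_i)\le8n+15LT=O(n),\qquad\val(x_1)-\val(x_i)\le4LT=O(n).
\end{equation}

Assumption (A) clearly holds. For (B), put $h(v')=h(v)$. Slacks only grow from one search to the next, so along any edge of $H_i$ the function $h$ changes by at most the length. By Theorem~\ref{thm:path}, outer vertices have $h\le4L$, and so the ends of ripe edges have $h\le7L$. No large old blossom can therefore be labeled.

Let $(c,x,\Omega,M)$ be the state after the last search, and let $F=F(M)$. If at least $T/2$ searches succeeded, we tighten and are in case a). Assume from now on that at least $T/2$ searches failed. If search $i$ took $t_i$ steps, the average of the $t_i$ is at least $L/2$.

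\smallskip
\emph{Transferring $\Delta_i$ to $G$.} A new vertex has at most two incident edges. So a non-singleton blossom that contains $v'$ contains all of $v,v',w',w$, where $vw\in M_i$. In particular it meets $V$ in an odd set. Let $\Gamma_i$ arise from $\Delta_i^\circ$ by dropping the singletons $\{v'\}$ and intersecting all other sets with $V$. Edges of $G$ that are present in $H_i$ have the same load under $\Gamma_i$ and $\Delta_i^\circ$.

Let $e=vw$ be a replaced edge. A blossom containing $v$ and $w$ has only one base, so it contains $v'$ and $w'$ as well. The matched edges $vv'$ and $ww'$ have load zero. It follows that
\[
\Gamma_i[e]\le-\Delta_i(\{v'\})-\Delta_i(\{w'\})=-\Delta_i[e'].
\]
One end of $e'$ can become inner only when the other end is outer. Hence $\Delta_i[e']\ge0$ and $\Gamma_i[e]\le0$. The same holds for a replaced stub, whose new vertex never becomes inner.

If search $i$ has $r_i$ roots, then $\val(\Delta_i)=r_it_i$. In each step there are at most $2n/L$ large outer blossoms, so dropping them costs at most $2n$. The singletons at the ends of a copy $e'$ add up to $\Delta_i[e']\le\ell_i(e')+2$, and the lengths of the copies add up to $\df(M_i,x_i)$. The remaining new vertices belong to the free non-roots and contribute at most $L$ each. Therefore
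\begin{equation}\label{eq:valG}
\val(\Gamma_i)\ge r_it_i-O(n).
\end{equation}
A blossom contains at most one root. So the roots satisfy
\begin{equation}\label{eq:roots}
\Gamma_i[v]\le t_i,\qquad\sum_{v\text{ root}}(t_i-\Gamma_i[v])\le2n .
\end{equation}
The at most $n/L$ other free vertices have $|\Gamma_i[v]|\le L$.

\smallskip
\emph{Averaging.} Let $\bar x$ be the function
\[
\frac1T\sum_{i=1}^T\bigl(x_i+\tfrac12\Gamma_i\bigr),
\]
lowered by $3$ on every singleton. It is non-negative on non-singletons, since $\Gamma_i(S)\ge-x_i(S)$ there. Recall that $\ell_i(e)=c_e-x_i[e]$. By~\eqref{eq:avg} and the bound $\Gamma_i[e]\le0$ for replaced edges, $\bar x$ is feasible for $c$.

Each blossom of $\Omega_i$ contains at most one vertex of $F$, and $x_i\ge x$. Thus~\eqref{eq:def1} gives $\df(M,x_i)\le\df(M,x)$, which is $O(n)$ by~\eqref{eq:drift}. By~\eqref{eq:valG} and~\eqref{eq:roots}, $\sum_{v\in F}\Gamma_i[v]-\val(\Gamma_i)\le O(n)$. Hence $\df(M,\bar x)=O(n)$. From~\eqref{eq:roots}, from $x_i\ge x$, and from the bound on the average of the $t_i$, we also get
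\[
\sum_{v\in F}\max\{0,\;x[v]+L/4-\bar x[v]\}=O(n).
\]
Apply Lemma~\ref{lem:laminar} with $\lambda=L/4$ and $D=O(n)$. We have $k\lambda\le n$ and $|F|\ge r-2T\ge r-8n/L$. The value therefore grows by at least $rL/4-O(n)$, which is case b). \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
We describe \textsc{Solve} for costs of absolute value at most $W$. It works in \emph{scales}. It keeps \emph{working costs}, which differ from the given ones only in that a few stubs have been made cheaper. Below, $\OPT$ refers to the working costs. A scale starts with a number $g$ and a function $x$ that is feasible for the working costs, has laminar support with sets of size at most $n/k$, and satisfies $\OPT-\val(x)\le g$. At first $x$ equals $-W$ on singletons and $g=2nW$. Let $K=400C$. If $n<2Kk$, we simply call Theorem~\ref{thm:edmonds} at most $n$ times instead.

\smallskip
\emph{One scale.} Starting from the working costs, repair $x$ with tolerance $g/10$. Let $u$ be the largest power of two with
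\[
(2K\ln n)\cdot Cnu\le g/10 .
\]
While the number $r$ of free vertices is at least $2Kk$, run a phase with unit $u$ and $L=\lceil Kn/r\rceil$. Note that $12\le L\le2Kn/r\le n/k$.

A phase of type a) multiplies $r$ by at most $1-1/(2K)$, so there are at most $2K\ln n$ of them. Together they cause a discount of at most $g/10$ and a loss in value of at most $g/10$. A phase of type b) gains at least $99Cnu$. The value never exceeds $\OPT$, since costs are only lowered. So there are at most $1.2g/(99Cnu)=O(\log n)$ phases of type b), with total discount at most $g/50$. The discount of the whole scale is less than $g/2$.

Now \emph{park} each of the fewer than $2Kk$ free vertices $v$: lower the cost of its stub to $x[v]$, in the state and in the working costs, and add the stub to $M$. The state is tight and $M$ is perfect. For the new working costs we thus have $\OPT-\val(x)\le g/2$. The next scale starts with $x$ and $g/2$, and all other discounts are forgotten.

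\smallskip
\emph{The end.} Stop after the first scale with $g\le\eta$, and keep its final state. Restore the given costs of all parked stubs, and remove these stubs from $M$. The state stays tight. If there were $s$ scales, at most $2Kks$ vertices are free. Match them by at most $2Kks$ calls of Theorem~\ref{thm:edmonds}. Finally, round to the largest power of two that is at most $\eta/(4n)$. The total discount is at most $\eta$, as required.

\smallskip
\emph{Size of the numbers.} Every state has $x[v]\le W$ and value at least $-O(nW)$. Since $\val(x)=\sum_vx[v]-\sum_Sx(S)(|S|-1)$, all its numbers are $O(nW)$ in absolute value. So the ratio $W/\eta$ grows by a factor $n^{O(1)}$ per level of recursion. The depth is at most $\log n$, and we shall start with $\eta=\frac12$. Hence every call has $s=O(\Lambda^2)$ scales and makes at most $R=O(\Lambda^3)$ repairs, whatever $k\ge2$ is. Each phase begins with a rounding, each call ends with one, and an exact search adds at most one binary digit. All numbers therefore have $\Lambda^{O(1)}$ bits.

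\smallskip
\emph{Running time.} Put $k=2R$. Apart from recursion, a call on $n$ vertices takes time $\Ot(n^2)$. The sets $B$ of one repair satisfy $\sum|B|^2\le n^2/k$. So the sum of the squared sizes of the calls at least halves from one level of recursion to the next, and the total time is $\Ot(n^2)$. There are $\Ot(n^2)$ phases altogether, so with high probability all of them behave as stated.

\smallskip
\emph{The original problems.} For a perfect matching, give each stub the cost $nW+1$. Then an optimal solution uses a stub only if the graph has no perfect matching. For a maximum-weight matching, negate the weights and give the stubs cost $0$. Call \textsc{Solve} with $\eta=\frac12$. It returns a perfect $M$ and a feasible $x$ with $c(M)\le\val(x)+\frac12$. As costs are integers, this proves $M$ optimal. The certificate can be checked in time $\Ot(n^2)$. We restart if the check fails or the time bound is exceeded. \qed
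\end{proof}

\section{Cheapest balancing and shortest paths}

We return to the oranges. Given node weights $w$, a level $\beta\ge\max_vw(v)$, and a price for incrementing each edge, the \emph{total deficit} is $D=\sum_v(\beta-w(v))$. The two reductions below are classical, see~\cite{Schrijver}. What matters here is that they create few vertices, while the number of edges is irrelevant.

\begin{theorem}\label{thm:app}
There are Las Vegas algorithms for the following problems.
\begin{enumerate}[i)]
\item Find a cheapest multiset of edge-increments that brings all weights to $\beta$, or report that none exists, in expected time $O(m+n)+D^2\log^{O(1)}(DW)$.
\item Find a shortest $s$--$t$ path in an undirected graph with integer lengths in $[-W,W]$ and no negative cycle, in expected time $\Ot(n^2)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For i), replace each vertex $v$ by $\beta-w(v)$ copies, and join all copies of adjacent vertices at the price of the edge. Perfect matchings of this graph on $D$ vertices correspond to balancing multisets of the same price.

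For ii), replace each vertex other than $s$ and $t$ by two copies joined at cost $0$. For a non-negative edge $vw$, join all copies of $v$ to all copies of $w$ at its length. For a negative edge $vw$, add two vertices joined at cost $0$. Join the first to the copies of $v$ at the length of the edge, and the second to the copies of $w$ at cost $0$. The negative edges form a forest, so there are at most $4n$ vertices.

A perfect matching corresponds to a multiset of edges with degree $1$ at $s$ and $t$ and degree $0$ or $2$ elsewhere, in which no negative edge is repeated. This is an $s$--$t$ path together with cycles of non-negative length, and every $s$--$t$ path arises in this way. In both cases Theorem~\ref{thm:main} applies. \qed
\end{proof}

\begin{remark}
The bound in i) is polynomial in $D$ and not in $\log D$. For large deficits it does not replace the strongly polynomial algorithms for weighted $b$-matching~\cite{Anstee,Gabow}. We do not know whether time $\Ot(n^2)$ is possible for arbitrary $b$.
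\end{remark}

\end{document}
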